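\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Distribution of cycle integrals]{On the distribution of cycle integrals of meromorphic modular forms}
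\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Certain linear combinations of cycle integrals of the meromorphic modular forms attached to CM points are known to be rational. We show that all other combinations become equidistributed modulo one as the CM point runs through the classes of a single discriminant, with at most $O(X^{1-\delta})$ exceptional discriminants up to $X$. In the same sense, the Abel--Jacobi images of CM cycles become equidistributed in the intermediate Jacobian. We also prove a Manin--Mumford theorem in higher weight: for a newform without complex multiplication, only finitely many elliptic curves have a generalized Heegner cycle which is torsion modulo algebraic equivalence.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Cycle integrals modulo one}
Let $k\geq 2$ and $\Gamma:=\SL_2(\Z)$. A class $\cA$ of positive definite integral binary quadratic forms of discriminant $d<0$ defines the meromorphic modular form
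\[
f_{k,\cA}(w):=\frac{|d|^{\frac{k+1}{2}}}{\pi}\sum_{A\in\cA}A(w,1)^{-k}
\]
of weight $2k$. Its poles are the roots $z_A\in\H$ of the forms $A\in\cA$. Let $Q$ be an integral form of non-square discriminant $D>0$, with oriented geodesic $C_Q$ and $c_Q:=\Gamma_Q\backslash C_Q$. If $C_Q$ contains no pole, we put
\[
I(\cA,Q):=|d|^{\frac k2-1}\int_{c_Q}f_{k,\cA}(w)Q(w,1)^{k-1}dw .
\]
This is a real number. Its sum over the classes $Q$ of discriminant $D$ is $|d|^{\frac k2-1}\tr_{f_{k,\cA}}(D)$.

For even $k$, Alfes-Neumann, Bringmann, and Schwagenscheidt \cite{ABS} proved that a combination $\sum_D a(D)\tr_{f_{k,\cA}}(D)$ with $a(D)\in\Q$ is rational if $\sum_Da(D)q^{-D}$ is the principal part of a weakly holomorphic form of weight $\frac32-k$ in the plus space. L\"obrich and Schwagenscheidt \cite{LS} refined this in terms of the cusp forms
\[
g_Q(z):=D^{k-\frac12}\sum_{Q'\sim Q}Q'(z,1)^{-k}\in S_{2k}(\Gamma).
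\]
They showed that an integral relation $\sum_ja_jg_{Q_j}=0$ forces the numbers $\sum_ja_jI(\cA,Q_j)$ to be rational, with denominators bounded independently of $\cA$. We determine what happens for all remaining combinations.

Throughout we set $\delta:=2^{-k-5}$. We call a set of negative discriminants \emph{thin} if it has $O(X^{1-\delta})$ elements in $[-X,0)$.

\begin{theorem}\label{thm cycle}
Let $a_1,\dots,a_r\in\R$ satisfy $\sum_ja_jg_{Q_j}\neq0$. As $d\to-\infty$ through the fundamental discriminants outside a thin set, the numbers
\[
\sum_{j=1}^ra_jI(\cA,Q_j),\qquad \cA\text{ of discriminant }d,
\]
become equidistributed modulo $1$.
\end{theorem}

The classes with a pole on one of the geodesics are left out; their proportion tends to zero. There is no average over $d$ in the statement, and it applies for instance to almost all prime discriminants.

\begin{example}
Let $k=6$. By \cite{KZ}, the sum of the $g_Q$ of discriminant $D$ is a fixed non-zero multiple of $c(D)\Delta$, where $\sum c(D)q^D=q-56q^4+120q^5-240q^8+\cdots$. Hence $d^2\tr_{f_{6,\cA}}(5)$ and $d^2\tr_{f_{6,\cA}}(8)$ are both equidistributed modulo $1$ in the sense of Theorem~\ref{thm cycle}, whereas $2\tr_{f_{6,\cA}}(5)+\tr_{f_{6,\cA}}(8)$ is rational by \cite{ABS}.
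\end{example}

\subsection{CM cycles in the intermediate Jacobian}
Theorem~\ref{thm cycle} has a geometric counterpart, which we state for arbitrary level $N$. Let $\cQ_{N,d}$ be the set of positive definite integral forms $[a,b,c]$ of discriminant $d$ with $N\mid a$. The functionals $f\mapsto\int_r^sf(w)p(w)dw$, with cusps $r,s$ and $p\in\Z[w]$ of degree at most $2k-2$, generate a lattice in the dual of $S_{2k}(\Gamma_0(N))$ by the theorems of Eichler--Shimura and Manin--Drinfeld. Let $J_{k,N}$ be the quotient torus. For $A\in\cQ_{N,d}$ the point
\[
\alpha(A):=\left(f\mapsto\int_{z_A}^{i\infty}f(w)A(w,1)^{k-1}dw\right)\in J_{k,N}
\]
depends only on the $\Gamma_0(N)$-class of $A$. Up to normalization and isogeny, $J_{k,N}$ is the cuspidal part of the intermediate Jacobian of a Kuga--Sato variety and $\alpha(A)$ is the Abel--Jacobi image of the CM cycle over $z_A$; see \cite{Schoen,Hopkins,Lilienfeldt}. Du \cite{Du} recently proved that the sums of these cycles of given discriminant are the coefficients of a modular form with values in the Chow group. The individual summands behave as follows.

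\begin{theorem}\label{thm jacobian}
Let $k\geq2$. As $d\to-\infty$ through the fundamental discriminants which are squares modulo $4N$ and lie outside a thin set, the points $\alpha(A)$ for $A\in\cQ_{N,d}/\Gamma_0(N)$ become equidistributed in $J_{k,N}$ with respect to Haar measure.
\end{theorem}

For $k=1$ the points lie on the image of the modular curve, and their distribution is the subject of Duke's theorem \cite{Duke}. For $k\geq2$ the Weyl sums oscillate with frequency $|d|^{(k-1)/2}$, which is out of the range of that theorem. Both results above follow from a general estimate for such sums. We write $e(x):=e^{2\pi ix}$ and $R^j:=R_{2j-2}\circ\dots\circ R_0$, where $R_\kappa:=2i\frac{\partial}{\partial z}+\frac\kappa y$ and $y:=\operatorname{Im}(z)$.

\begin{theorem}\label{thm weyl}
Let $k\geq2$, let $\mathcal U\subset\H$ be open, and let $\phi:\mathcal U\to\R$ be a smooth function such that $R^k\phi$ has no zeros. Let $u\in C_c^\infty(\mathcal U)$ and
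\[
S(d):=\sum_{A\in\cQ_{N,d}}u(z_A)\,e\left(|d|^{\frac{k-1}{2}}\phi(z_A)\right).
\]
Then $|S(d)|\leq|d|^{\frac12-2\delta}$ for all but $O(X^{1-2\delta}\log X)$ fundamental discriminants $d\in[-X,0)$. The implied constant depends on $k,N,\phi$, and $u$.
\end{theorem}

\subsection{Poles at arbitrary points}\label{sec intro torsion}
If the pole is not a CM point, the CM cycle is replaced by the generalized Heegner cycle of Bertolini, Darmon, and Prasanna \cite{BDP}. Let $m\geq1$ and $N\geq5$, let $Y:=Y_1(N)$, and let $W/\Q$ be the smooth projective Kuga--Sato variety of dimension $m+1$. Its fiber over $x\in Y(\C)$ is the power $E_x^m$ of an elliptic curve. Applying the usual projectors to the graph of $E_x^m\hookrightarrow W$, one obtains for each newform $f$ of weight $m+2$ and level dividing $N$ a homologically trivial cycle
\[
\Delta_{f,x}\in\mathrm{CH}^{m+1}(W\times E_x^m)\otimes\Q;
\]
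see Section~\ref{sec kuga}. We call $x$ a \emph{torsion point for $f$} if a non-zero multiple of $\Delta_{f,x}$ is algebraically equivalent to zero.

\begin{theorem}\label{thm finite}
A newform of weight at least $3$ without complex multiplication has only finitely many torsion points in $Y(\C)$.
\end{theorem}

This is an analogue in higher weight of Raynaud's theorem \cite{Raynaud}. The closest earlier results, due to Schoen \cite{Schoen}, Bertolini, Darmon, Lilienfeldt, and Prasanna \cite{BDLP}, and Lilienfeldt \cite{Lilienfeldt}, produce infinitely many independent cycles within one isogeny class of CM curves. The arithmetic input for Theorem~\ref{thm finite} is the following bound, in which the height of the elliptic curve does not appear. Here $H_f\subset H^{m+1}(W(\C),\Q)$ is the summand belonging to $f$ and its conjugates, and $L_f$ is the projection of the integral cohomology to $H_f$.

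\begin{theorem}\label{thm galois}
Let $f$ be as in Theorem~\ref{thm finite}. There are constants $C,c>0$ such that for every number field $K$ and every elliptic curve $E/K$, each element of
\[
L_f\otimes\Sym^mH^1(E(\C),\Z)\otimes\Q/\Z(m+1)
\]
fixed by $G_K:=\mathrm{Gal}(\overline\Q/K)$ has order at most $C[K:\Q]^c$.
\end{theorem}

\begin{remark}
These results fall short of what one would like to know in three respects.
\begin{enumerate}
\item We do not prove that any single $I(\cA,Q)$ is irrational. In particular, the algebraicity questions for harmonic Maass forms in \cite{ABrS} are not answered here.
\item We cannot remove the thin sets from Theorems~\ref{thm cycle} and~\ref{thm jacobian}.
\item Our proof of Theorem~\ref{thm galois} does not apply to newforms with complex multiplication.
\end{enumerate}
\end{remark}

\subsection{Outline of the proofs}
The forms of one discriminant lie on a hyperboloid which contains no lines, so van der Corput's method cannot be applied to $S(d)$ itself. However, multiplication by a prime ideal permutes the classes. Averaging over small primes and applying the Cauchy--Schwarz inequality leads to correlations between a form and its image under a rational isometry. These may be summed over $d$, and then they run over a full lattice. The $k$-th derivative of the new phase is detected by $R^k$. Since $R^k\phi$ has non-zero weight, this derivative can be small only for isometries near a hypersurface. The use of small split primes goes back to Linnik \cite{Linnik}, and the Cauchy--Schwarz step is modelled on the criteria of K\'atai \cite{Katai} and Bourgain, Sarnak, and Ziegler \cite{BSZ}.

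Theorem~\ref{thm finite} follows the strategy of Pila and Zannier \cite{PZ}. The Abel--Jacobi images of the $\Delta_{f,x}$ lie on a transcendental curve in a torus which does not depend on $x$. By Theorem~\ref{thm galois}, the conjugates of a torsion point of large degree would give too many rational points on this curve. To prove Theorem~\ref{thm galois} we use homotheties, as Lang did in \cite{Lang}, but only on the side of $f$. The unknown Galois action on $E$ is eliminated by the fact that a repeated eigenvalue of $\Sym^m$ of an element of $\SL_2$ is a root of unity.

\subsection{Organization of the paper}
Section~\ref{sec prelim} contains the computations with raising operators and the description of the Abel--Jacobi images. Theorem~\ref{thm weyl} is proved in Section~\ref{sec weyl}, and Theorems~\ref{thm cycle} and~\ref{thm jacobian} are deduced from it in Section~\ref{sec equi}. Sections~\ref{sec galois} and~\ref{sec finite} treat Theorems~\ref{thm galois} and~\ref{thm finite}.

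\section{Preliminaries}\label{sec prelim}

\subsection{Raising operators}
For $z\in\H$ let $A_z$ be the real form with $A_z(w,1)=y^{-1}(w-z)(w-\overline z)$. Every positive definite real form satisfies $A=\frac12|\disc A|^{1/2}A_{z_A}$. For $h\in\SL_2(\R)$ we have $z_{A\circ h}=h^{-1}z_A$ and $R^j(\phi\circ h)=(R^j\phi)|_{2j}h$. For $s\in\Z$ and $w\in\C$, induction on $j$ gives
\begin{equation}\label{eq raising}
R^j\left(A_z(w,1)^{-s}\right)=s(s+1)\cdots(s+j-1)\,y^{s-j}(w-z)^{-s-j}(w-\overline z)^{j-s},
\end{equation}
where $R^j$ acts on $z$.

\begin{lemma}\label{lem derivative}
Let $\Theta$ be a smooth function on an open set of real forms, and let $v_z$ be the complex form with $v_z(w,1)=y^{-2}(w-\overline z)^2$. Then
\[
R^k\left(\Theta(A_z)\right)=(-1)^k\,\mathrm D^k\Theta(A_z)(v_z,\dots,v_z),
\]
where $\mathrm D^k\Theta$ is the $k$-th total derivative, extended complex multilinearly.
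\end{lemma}

\begin{proof}
By \eqref{eq raising} with $s=-1$ we have $R_0A_z=-v_z$ and $R_2v_z=0$. The claim follows by induction from the chain rule and the Leibniz rule.
\end{proof}

\subsection{Cycle integrals and Eichler integrals}
The next lemma is a version of a computation in \cite{LS}. Geodesics are oriented $\SL_2(\R)$-equivariantly, with $C_{[0,1,0]}$ running from $0$ to $i\infty$.

\begin{lemma}\label{lem cycle}
There is a real-valued, real-analytic, $\Gamma$-invariant function $\phi_Q$ on $\H\setminus\Gamma C_Q$ such that, for $\cA$ of fundamental discriminant $d<-4$ and $A\in\cA$,
\[
I(\cA,Q)=\frac{2^k}{\pi}|d|^{\frac{k-1}{2}}\phi_Q(z_A),\qquad R^k\phi_Q=(-1)^k(k-1)!\,g_Q .
\]
\end{lemma}

\begin{proof}
Let $\phi_Q(z)$ be the integral of $\sum_{\gamma\in\Gamma/\{\pm1\}}(A_z\circ\gamma)(w,1)^{-k}Q(w,1)^{k-1}dw$ over $c_Q$. The first formula is then immediate. The series converges locally uniformly away from its poles, even if $z$ and $\overline z$ are treated as independent variables, so it may be differentiated termwise. Unfolding gives
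\[
\phi_Q(z)=\sum_{Q'\sim Q}\int_{C_{Q'}}A_z(w,1)^{-k}Q'(w,1)^{k-1}dw .
\]
To study one term we may assume by equivariance that $Q'=[0,\sqrt D,0]$. The poles $z$ and $\overline z$ lie on the same side of the imaginary axis. We can therefore rotate the path to the real half-line on the other side, which shows that the term is real. By \eqref{eq raising}, its image under $R^k$ is
\[
\frac{(2k-1)!}{(k-1)!}D^{\frac{k-1}{2}}\int_0^{i\infty}\frac{w^{k-1}dw}{(w-z)^{2k}}=(-1)^k(k-1)!\,D^{\frac{k-1}{2}}z^{-k},
\]
as one sees by moving the path to the ray $w=-zt$ and evaluating a beta integral. The right-hand side equals $(-1)^k(k-1)!\,D^{k-\frac12}Q'(z,1)^{-k}$.
\end{proof}

\begin{lemma}\label{lem eichler}
For $f\in S_{2k}(\Gamma_0(N))$ put $\phi_f(z):=\re\int_z^{i\infty}f(w)A_z(w,1)^{k-1}dw$. Then
\[
R^k\phi_f=-i\,4^{k-1}(k-1)!\,f .
\]
\end{lemma}

\begin{proof}
Use \eqref{eq raising} with $s=1-k$. At $w=z$ the right-hand side vanishes for $j<k-1$ and equals $4^{k-1}(k-1)!$ for $j=k-1$. For $j=k$ it vanishes identically. Thus $R^k$ maps the integral to the boundary term $-2i\,4^{k-1}(k-1)!f(z)$. It annihilates the complex conjugate of the integral, whose lower limit depends only on $\overline z$.
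\end{proof}

\subsection{Kuga--Sato varieties}\label{sec kuga}
We refer to \cite{Scholl} and \cite[Section~2]{BDP} for the following facts. There is a projector $\varepsilon_W$, a rational combination of fiberwise automorphisms of $W$, such that $\varepsilon_WH^*(W)$ lies in degree $m+1$ and has Hodge types $(m+1,0)$ and $(0,m+1)$. Its holomorphic forms are $\omega_g=g(\tau)d\tau\wedge dz_1\wedge\dots\wedge dz_m$ for $g\in S_{m+2}(\Gamma_1(N))$. A similar projector $\varepsilon_E$ on $E^m$ cuts out $\Sym^mH^1(E)\subset H^m(E^m)$. Let $\Delta_x$ be the image under $\varepsilon_W\varepsilon_{E_x}$ of the graph of $E_x^m\hookrightarrow W$. It is homologically trivial, since these projectors annihilate all cohomology of even degree.

Hecke operators provide a correspondence $t_f$ on $W$, defined over $\Q$, which acts on cohomology as the orthogonal projector onto $H_f$. We fix any such $t_f$ and put $\Delta_{f,x}:=t_f\Delta_x$. Let $Z_x$ be a fixed, sufficiently divisible multiple of $\Delta_{f,x}$, so that it is an integral cycle with trivial integral cohomology class. The projector
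\[
\Pi:H^{2m+1}(W\times E_x^m,\Q)\to H_f\otimes\Sym^mH^1(E_x,\Q)
\]
defines a quotient $J_x$ of the intermediate Jacobian, with lattice $L_f\otimes\Sym^mH^1(E_x,\Z)$. We write $\AJ_f$ for the Abel--Jacobi map followed by the projection to $J_x$. Let $S_f$ be the space of cusp forms $g$ with $\omega_g\in H_f\otimes\C$, and let $x(\tau)\in Y(\C)$ be the image of $\tau\in\H$. For CM curves the next lemma is contained in \cite{BDLP}.

\begin{lemma}\label{lem normal}
Parallel transport identifies all $J_{x(\tau)}$ with one complex torus $V/\Lambda$. There is a holomorphic map $\nu:\H\to V$ lifting $\tau\mapsto\AJ_f(Z_{x(\tau)})$. In suitable complex affine coordinates on $V$, its components are
\[
\int_{i\infty}^\tau g(w)w^jdw,\qquad 0\leq j\leq m,
\]
where $g$ runs through a basis of $S_f$.
\end{lemma}

\begin{proof}
In view of the Hodge types of $H_f$, the step $F^{m+1}$ of the Hodge filtration on the image of $\Pi$ is $S_f\otimes\Sym^mH^1(E_x,\C)$. This subspace is flat, which proves the first claim. The linear forms on $V$ are given by the classes $\omega_g\wedge\eta$ in it.

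By functoriality it suffices to treat a fixed multiple of $\Delta_x$ in place of $Z_x$. Such a multiple is supported on $E_x^m\times E_x^m$, and there it is homologous to $\sum_i\gamma_i\times\gamma_i'$, where $(\gamma_i)$ and $(\gamma_i')$ are integral cycles forming bases of $\Sym^mH_1(E_x,\Q)$. This homology contributes nothing to the Abel--Jacobi integral, because $\omega_g$ vanishes on $E_x^m$. As $\varepsilon_WH_m(W,\Q)=0$, we may assume that $\gamma_i=\partial c_i$ for chains $c_i$ in $W(\C)$. Up to sign, the Abel--Jacobi image is thus
\[
\omega_g\wedge\eta\mapsto\sum_i\int_{c_i}\omega_g\int_{\gamma_i'}\eta .
\]
When $\tau$ moves, we add to $c_i$ the chain swept out by $\gamma_i$. Then $\int_{c_i}\omega_g$ has derivative $\pm g(\tau)\int_{\gamma_i}dz_1\wedge\dots\wedge dz_m$. These last integrals form a basis of the polynomials in $\tau$ of degree at most $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm weyl}}\label{sec weyl}

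It suffices to count the exceptions with $X/2<|d|\leq X$ for large $X$. We put
\[
B:=X^{\frac12},\qquad P:=B^{2^{-k-1}}=X^{8\delta},
\]
and let $\cP$ be the set of primes in $(P,2P]$. These do not divide $2N$. Let $L$ be the lattice of all integral forms $[a,b,c]$ with $N\mid a$. For positive definite real forms with $z_A\in\mathcal U$ we set
\[
\Psi(A):=|\disc A|^{\frac{k-1}{2}}\phi(z_A),\qquad\psi_0(A):=u(z_A)e(\Psi(A)),
\]
and we extend $\psi_0$ by zero. The function $\Psi$ is homogeneous of degree $k-1$.

\subsection{Averaging over primes}
On $\Gamma_0(N)$-invariant functions on $\cQ_{N,d}$ consider the inner product $\langle\,\cdot\,,\cdot\,\rangle_d$ given by summing over classes, each weighted by the inverse order of its stabilizer in $\Gamma_0(N)/\{\pm1\}$. For $n$ prime to $N$ let $\cM_n$ be the set of integral matrices of determinant $n$ whose lower left entry is divisible by $N$. Write $h_\gamma:=\gamma/\sqrt{\det\gamma}$ and
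\[
\cT_n\psi(A):=\sum_{\substack{\gamma\in\cM_n/\Gamma_0(N)\\ A\circ h_\gamma\in L}}\psi(A\circ h_\gamma).
\]
If $\psi$ and $\psi'$ are obtained by summing finitely supported functions $\psi_1$ and $\psi_1'$ over $\Gamma_0(N)/\{\pm1\}$, then unfolding yields
\begin{equation}\label{eq unfold}
\langle\cT_n\psi,\psi'\rangle_d=\frac12\sum_{\gamma\in\cM_n}\ \sum_{\substack{A\in\cQ_{N,d}\\ A\circ h_\gamma\in L}}\psi_1(A\circ h_\gamma)\overline{\psi_1'(A)} .
\end{equation}
Since $\gamma\mapsto n\gamma^{-1}$ preserves $\cM_n$, the operator $\cT_n$ is self-adjoint. For distinct $p,q\in\cP$ we have $\cT_p\cT_q=\cT_{pq}$. Indeed, cosets multiply as for the usual Hecke operators, and the intermediate form automatically lies in $p^{-1}L\cap q^{-1}L=L$.

The cosets in $\cM_p/\Gamma_0(N)$ correspond to the lines in $\mathbb F_p^2$, and $A\circ h_\gamma\in L$ if and only if $A$ vanishes on the corresponding line. For fundamental $d$ this gives $\cT_p1=1+\left(\frac dp\right)$.

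From now on let $\psi$ be the sum of $\psi_0$ over $\Gamma_0(N)/\{\pm1\}$. It is bounded, and $S(d)=\langle\psi,1\rangle_d$. For fundamental $d$ the Cauchy--Schwarz inequality shows that
\begin{equation}\label{eq cauchy}
|S(d)|\sum_{p\in\cP}\left(1+\left(\frac dp\right)\right)\leq\langle1,1\rangle_d^{\frac12}\,\mathcal E(d)^{\frac12},\qquad \mathcal E(d):=\Big\|\sum_{p\in\cP}\cT_p\psi\Big\|_d^2 .
\end{equation}

\subsection{The correlations}
Fix a non-negative $\omega\in C_c^\infty((0,2))$ which equals $1$ on $[\frac12,1]$.

\begin{proposition}\label{prop energy}
Summing over all negative discriminants, we have $\sum_d\omega(|d|/X)\mathcal E(d)\ll B^3P$.
\end{proposition}

\begin{proof}
We expand the square. By reduction theory there are $O(B^3)$ classes with $|d|\leq2X$, and $O(B^3/p^3)$ of them are divisible by $p$. We have $\cT_p\psi(A)\ll p$ for the latter and $\cT_p\psi(A)\ll1$ for all others. Hence the diagonal terms contribute $O(B^3P)$.

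By \eqref{eq unfold}, the remaining terms are bounded by
\begin{equation}\label{eq offdiagonal}
\sum_\gamma\Big|\sum_{A\in L_\gamma}\omega\left(\frac{|\disc A|}{X}\right)u(h_\gamma^{-1}z_A)\overline{u(z_A)}\,e(\Theta_\gamma(A))\Big|,\qquad\Theta_\gamma(A):=\Psi(A\circ h_\gamma)-\Psi(A).
\end{equation}
Here $\gamma$ runs through the sets $\cM_n$ with $n=pq$ for distinct $p,q\in\cP$, and $A$ runs through the positive definite elements of
\[
L_\gamma:=\{A\in L:A\circ h_\gamma\in L\}.
\]
This lattice contains $nL$ and has index $n\asymp P^2$ in $L$. Only those $\gamma$ contribute for which $h_\gamma$ lies in a fixed compact set. Their entries are $O(P)$, so there are $O(P^4)$ of them.

Cut $L\otimes\R$ into cubes of side length $B/P$. We need to consider only the $O(P^7)$ pairs $(C,\gamma)$ for which the smooth weight in \eqref{eq offdiagonal} does not vanish identically on the cube $C$. For these pairs $B^{-1}C$ and $B^{-1}C\circ h_\gamma$ lie in a fixed compact subset of the domain of $\Psi$. We have $|L_\gamma\cap C|\ll B^3/P^5$, so the trivial bound for \eqref{eq offdiagonal} is $O(B^3P^2)$ and we have to save a factor $P$. The weight varies by $O(1/P)$ on $C$, so we may replace it by a constant.

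Let $A_C$ be the center of $C$ and $z_C$ its root. Put
\[
G:=R^k\phi,\qquad\Phi_z(\gamma):=\left(G|_{2k}h_\gamma^{-1}\right)(z).
\]
We call $(C,\gamma)$ \emph{bad} if $|\Phi_{z_C}(\gamma)-G(z_C)|\leq K_0/P$, where $K_0$ is a large constant chosen below.

We first count the bad pairs. As a function of a real matrix $\gamma$ of positive determinant with $\gamma^{-1}z\in\mathcal U$, the quantity $\Phi_z(\gamma)$ is smooth, non-zero, and homogeneous of degree $0$. Left multiplication by the stabilizer of $z$ in $\SL_2(\R)$ multiplies it by a non-trivial character of this circle group. Hence its gradient is nowhere zero. Near each point $(z,\gamma)$, some partial derivative of its real or imaginary part with respect to $\gamma$ is therefore bounded away from zero. By compactness and Fubini's theorem, the set of $\gamma$ where $\Phi_z$ is within $O(1/P)$ of a given value has volume $O(1/P)$, as long as $(z,\gamma)$ is confined to a fixed compact set. The cubes of side length $1/P$ around the points $\gamma/P$, with $(C,\gamma)$ bad, are disjoint and lie in such a set. Thus each $C$ belongs to $O(P^3)$ bad pairs, and the bad pairs contribute $O(P^6\cdot B^3/P^5)=O(B^3P)$.

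Now suppose that $(C,\gamma)$ is not bad. We have $\Theta_\gamma(A_z)=2^{k-1}(\phi(h_\gamma^{-1}z)-\phi(z))$, which $R^k$ maps to $2^{k-1}(\Phi_z(\gamma)-G(z))$. By Lemma~\ref{lem derivative} and homogeneity, the tensor $\mathrm D^k\Theta_\gamma(A_C)$ has norm $\gg K_0/(PB)$. A polynomial of degree $k$ is determined by its values on a fixed finite subset of $L$. So for some $v$ in this subset we have
\[
\frac{K_0}{PB}\ll\left|\partial_v^k\Theta_\gamma(A_C)\right|\ll\frac1B .
\]
The derivatives of order $k+1$ are $O(B^{-2})$ on $C$, so $\partial_v^k\Theta_\gamma$ varies by $O(1/(PB))$ on $C$. None of these implied constants depends on $K_0$. We choose $K_0$ so large that $\partial_v^k\Theta_\gamma$ varies by a factor of at most $2$.

Split $L_\gamma\cap C$ into progressions with difference $nv$. Each has length $O(T)$, where $T:=B/P^3$, and there are $O(B^3/(P^5T))$ of them. On each progression the function $t\mapsto\Theta_\gamma(A+tnv)$ has $k$-th derivative of order of magnitude $\lambda$, where
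\[
P^{2k-1}/B\ll\lambda\ll P^{2k}/B .
\]
Put $\kappa:=1/(2^k-2)$. Van der Corput's $k$-th derivative test \cite[Theorems~5.9 and~5.13]{Titchmarsh} bounds the sum over one progression by a constant times
\[
1+T\lambda^\kappa+T^{1-2^{2-k}}\lambda^{-\kappa}\leq1+T\left(\lambda^\kappa+(T^2\lambda)^{-\kappa}\right)\ll1+T\left(\frac{P^{2k}}{B}\right)^\kappa\ll\frac TP .
\]
Here we used $2^{2-k}\geq2\kappa$, $T^2\lambda\gg BP^{2k-7}\geq B/P^{2k}$, and $B=P^{2^{k+1}}$. This is the required saving.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm weyl}]
For $p\neq q$ the Jacobi symbol $\left(\frac{\cdot}{pq}\right)$ has mean zero over a period. Hence
\[
\sum_{|d|\leq X}\Big(\sum_{p\in\cP}\Big(\frac dp\Big)\Big)^2\ll X|\cP|+P^4 .
\]
Apart from $O(X/|\cP|)$ values of $d$, the sum over $p$ on the left of \eqref{eq cauchy} is therefore at least $|\cP|/2\gg P/\log P$. We sum \eqref{eq cauchy} over the other fundamental $d$ with $X/2<|d|\leq X$. By Proposition~\ref{prop energy} and the Cauchy--Schwarz inequality we obtain $\sum|S(d)|\ll B^3P^{-1/2}\log P$. Since $|d|^{\frac12-2\delta}\asymp BP^{-1/4}$, the number of exceptions is $O(XP^{-1/4}\log P)=O(X^{1-2\delta}\log X)$.
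\end{proof}

\section{Proofs of Theorem~\ref{thm cycle} and Theorem~\ref{thm jacobian}}\label{sec equi}

We treat both theorems together, with $N=1$ in the first. The non-trivial characters of $\R/\Z$ are $t\mapsto e(nt)$ with $n\neq0$. Those of $J_{k,N}$ are $\ell\mapsto e(\re\ell(f))$ for countably many non-zero $f\in S_{2k}(\Gamma_0(N))$. By Lemmas~\ref{lem cycle} and~\ref{lem eichler}, every Weyl sum has the shape
\begin{equation}\label{eq weyl sum}
\sum_{A\in\cQ_{N,d}/\Gamma_0(N)}e\left(|d|^{\frac{k-1}{2}}\phi(z_A)\right).
\end{equation}
Here $\phi$ is real, it is smooth away from finitely many $\Gamma$-orbits of the geodesics $C_Q$, and $R^k\phi$ is a non-zero cusp form. The summand depends only on the class of $A$. The number of classes is at least the class number $h(d)$ by \cite[Section~I.1]{GKZ}. So it suffices to show that \eqref{eq weyl sum} is $o(h(d))$ outside one thin set, for all of these countably many $\phi$.

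Let $\mathcal U$ be the complement of the $\Gamma$-translates of the geodesics and of the zeros of $R^k\phi$. It is open and of full measure. For each $j\geq1$ choose a smooth $\Gamma$-invariant function $0\leq U_j\leq1$ whose support is compact in $\Gamma\backslash\mathcal U$ and whose hyperbolic mean is at least $1-1/j$. Write $U_j$ as the sum over $\Gamma_0(N)/\{\pm1\}$ of some $u_j\in C_c^\infty(\mathcal U)$. By Duke's theorem \cite{Duke}, the CM points of fundamental discriminant $d\to-\infty$ become equidistributed in $\Gamma\backslash\H$. Hence \eqref{eq weyl sum} differs from the sum $S(d)$ attached to $(\phi,u_j)$ by at most
\[
[\Gamma:\Gamma_0(N)]\left(\frac1j+o(1)\right)h(d).
\]
Theorem~\ref{thm weyl} and Siegel's bound $h(d)\gg|d|^{\frac12-\delta}$ give $S(d)=o(h(d))$ outside an exceptional set with $O(X^{1-2\delta}\log X)$ elements in $[-X,0)$.

Finally, enumerate the pairs $(\phi,j)$. After deleting finitely many elements, the $i$-th exceptional set has at most $2^{-i}X^{1-\delta}$ elements in $[-X,0)$ for every $X$. The union of these sets is thin. Outside it, every sum \eqref{eq weyl sum} is $o(h(d))$, since $j$ is arbitrary. \qed

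\section{Proof of Theorem~\ref{thm galois}}\label{sec galois}

Let $F$ be the coefficient field of $f$ and $\mathcal O$ its ring of integers. The Galois module $L_f\otimes\widehat\Z$ is commensurable with a sum of copies of $T=\prod_\lambda T_\lambda$, where $\lambda$ runs through the primes of $\mathcal O$ and $T_\lambda$ is free of rank two over $\mathcal O_\lambda$. Passing to a commensurable module only affects $C$, so we work with $T$. Let $\rho$ be the Galois action on $T$ and $\chi$ the cyclotomic character.

We use the open image theorem of Ribet and Momose in the adelic form of Loeffler \cite[Theorem~2.3.1]{Loeffler}. It provides a quaternion algebra $\mathbb B$ over a subfield of $F$, split by $F$, such that $(\rho,\chi)$ maps an open subgroup of $G_\Q$ onto an open subgroup of the finite adelic points of
\[
\left\{(b,\mu)\in\mathbb B^\times\times\mathbb G_m:\mathrm{Nrd}(b)=\mu^{-m-1}\right\}.
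\]

\begin{lemma}\label{lem image}
There are an integer $M\geq1$ and elements $\sigma_1,\sigma_2,\sigma_3\in G_\Q$ with the following properties.
\begin{enumerate}
\item For each $u\in\widehat\Z^\times$ with $u\equiv1\pmod M$ there is a $\sigma\in G_\Q$ with $\rho(\sigma)=u^{-m-1}$ and $\chi(\sigma)=u^2$.
\item For all $a_1,a_2,a_3\geq1$ and all $\lambda$, the $\mathcal O_\lambda$-algebra generated by the $\rho(\sigma_i)^{a_i}$ contains $Ma_1a_2a_3\End(T_\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is immediate from openness. For the second, the image of $\rho$ contains a product $\prod_\ell U_\ell$ with $U_\ell$ open in the norm one group of $\mathbb B\otimes\Q_\ell$, so we can prescribe $\rho(\sigma_i)$ at each $\ell$ separately.

For almost all $\ell$ the group $U_\ell$ contains $\SL_2(\Z_\ell)$ with respect to bases of the $T_\lambda$, $\lambda\mid\ell$. There we take the two standard unipotent matrices and the identity. The algebra then contains $a_1$ times one off-diagonal matrix unit and $a_2$ times the other, hence $a_1a_2\End(T_\lambda)$.

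For each remaining $\ell$, let $X_1,X_2,X_3$ be a basis of the trace zero part of $\mathbb B$ over its center, multiplied by a high power of $\ell$, and take the elements $\exp(X_i)$. As $X_i^2$ is a small scalar, $\exp(aX_i)$ is an integral scalar plus a unit times $aX_i$. Thus the algebra contains $a_iX_i$. Since $1,X_1,X_2,X_3$ span a submodule of finite index in $\End(T_\lambda)$, it remains to enlarge $M$.
\end{proof}

\begin{lemma}\label{lem null}
There are positive integers $c_0,c_1,c_2$, depending only on $m$, such that $c_0(u^{c_1}-1)^{c_2}$ lies in the ideal of $\Z[\SL_2][u]$ generated by the $m\times m$ minors of $u\Sym^m(\gamma)-1$, where $\gamma$ is the universal element of $\SL_2$.
\end{lemma}

\begin{proof}
Suppose that all these minors vanish at a complex point. Then $u^{-1}$ is a repeated eigenvalue of the $(m+1)\times(m+1)$ matrix $\Sym^m(\gamma)$. If $\gamma$ has eigenvalues $\mu^{\pm1}$, this means that $u^{-1}=\mu^j=\mu^{j'}$ with $0<|j-j'|\leq2m$. Hence $u^{(2m)!}=1$. Now apply the Nullstellensatz and clear denominators.
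\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm galois}]
Let $n:=[K:\Q]$ and let $\xi$ be a fixed element, of order $N_0$. Choose $1\leq a_i\leq n$ with $\sigma_i^{a_i}\in G_K$, and put $M':=Ma_1a_2a_3$. The $u$ for which Lemma~\ref{lem image}~(1) can be satisfied with $\sigma\in G_K$ form a subgroup $U\subset\widehat\Z^\times$ of index at most $Mn$.

Fix $\lambda$, with uniformizer $\varpi$, and put $S_\lambda:=\Sym^mH^1(E_{\overline\Q},\mathcal O_\lambda)(m+1)$. If the $\lambda$-component of $\xi$ has annihilator $\lambda^t$ with $t\geq1$, it corresponds to a primitive vector of $T_\lambda\otimes S_\lambda$ which is fixed modulo $\lambda^t$. By the theory of elementary divisors, this vector is congruent to
\[
e_1\otimes s_1+\varpi^re_2\otimes s_2,\qquad 0\leq r\leq t,
\]
where $e_1,e_2$ is a basis of $T_\lambda$ and $s_1,s_2$ is part of a basis of $S_\lambda$. The line spanned by $e_1$ modulo $\lambda^r$ is stable under $G_K$. By Lemma~\ref{lem image}~(2) we get $\lambda^r\mid M'$.

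Next let $u\in U$, with corresponding $\sigma\in G_K$. On $H^1(E_{\overline\Q},\mathcal O_\lambda)$ the element $\sigma$ has determinant $u^{-2}$, so it acts as $u^{-1}\gamma$ with $\gamma\in\SL_2(\mathcal O_\lambda)$. It therefore acts on $T_\lambda\otimes S_\lambda$ as
\[
u^{-m-1}\cdot u^{-m}\cdot u^{2m+2}\left(1\otimes\Sym^m(\gamma)\right)=1\otimes u\Sym^m(\gamma).
\]
Hence $u\Sym^m(\gamma)-1$ annihilates both $s_1$ and $s_2$ modulo $\lambda^{t-r}$, and all its $m\times m$ minors are divisible by $\lambda^{t-r}$. Lemma~\ref{lem null} now shows that $\lambda^t$ divides $c_0M'(u^{c_1}-1)^{c_2}$. As $\lambda$ was arbitrary, so does $N_0$.

Let $N_1$ be the least positive integer with $N_0\mid c_0M'N_1^{c_2}$. Then $u^{c_1}\equiv1\pmod{N_1}$ for all $u\in U$. This congruence has $O_\varepsilon(N_1^\varepsilon)$ solutions, while the image of $U$ modulo $N_1$ has at least $\varphi(N_1)/(Mn)$ elements. Thus $N_1\ll n^2$ and $N_0\ll n^{3+2c_2}$.
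\end{proof}

\section{Proof of Theorem~\ref{thm finite}}\label{sec finite}

\subsection{The order of the Abel--Jacobi image}
Let $x\in Y(\overline\Q)$, with $\overline\Q\subset\C$, and put $K:=\Q(x)$ and $E:=E_x$. Both $E$ and $Z_x$ are defined over $K$.

\begin{lemma}\label{lem algebraic}
The map $\AJ_f$ vanishes on the algebraically trivial cycles of codimension $m+1$ on $(W\times E^m)_{\overline\Q}$.
\end{lemma}

\begin{proof}
Such a cycle is the image of a divisor of degree zero on a curve $\mathcal C$ under a correspondence defined over a number field. It suffices to show that the induced map from $H^1(\mathcal C,\Q_\ell)(-m)$ to $H_f\otimes\Sym^mH^1(E,\Q_\ell)$ is zero. Its image $H'$ is stable under an open subgroup of $G_K$, and any two of its Hodge--Tate weights differ by at most $1$.

Let $\mathfrak g$ be the Lie algebra over $\C_\ell$ of the Zariski closure of $G_K$ acting on $(H_f\otimes\Q_\ell)\oplus H^1(E,\Q_\ell)$. It contains the semisimple operator $h$ which defines the Hodge--Tate grading at a place above $\ell$ \cite{Sen}. Let $\mathfrak n^\pm\subset\mathfrak g$ be the eigenspaces of $\mathrm{ad}(h)$ with eigenvalues $\pm(m+1)$. Since $m+1\geq2$, they annihilate both $H^1(E)$ and $H'$.

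On the other hand, $H_f\otimes\C_\ell$ is a sum of two-dimensional $\mathfrak g$-modules. On each of them the eigenvalues of $h$ differ by $m+1$, and $\mathfrak g$ acts through the full algebra $\mathfrak{gl}_2$ by the open image theorem. So $\mathfrak n^\pm$ map onto the two root spaces. It follows that no non-zero vector of $H_f\otimes\Sym^mH^1(E)\otimes\C_\ell$ is annihilated by both $\mathfrak n^+$ and $\mathfrak n^-$. Hence $H'=0$.
\end{proof}

\begin{proposition}\label{prop order}
If $x\in Y(\overline\Q)$ is a torsion point for $f$, then $\AJ_f(Z_x)$ has finite order at most $C[K:\Q]^c$.
\end{proposition}

\begin{proof}
By specialization, a multiple of $Z_x$ is algebraically trivial already over $\overline\Q$. Algebraically trivial classes form a divisible group. So there is such a class $Z'$ for which $Z_x-Z'$ is torsion in the Chow group. By Lemma~\ref{lem algebraic} we have $\AJ_f(Z_x)=\AJ_f(Z_x-Z')$.

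Bloch \cite{Bloch} constructed a Galois equivariant map from the torsion of $\mathrm{CH}^{m+1}$ to $H^{2m+1}(\,\cdot\,,\Q/\Z(m+1))$, and showed that it agrees with the Abel--Jacobi map on homologically trivial torsion cycles. As $\Pi$ commutes with $G_K$, we find for $\sigma\in G_K$ that
\[
\sigma\AJ_f(Z_x-Z')=\AJ_f(Z_x-\sigma Z')=\AJ_f(Z_x-Z'),
\]
again by Lemma~\ref{lem algebraic}. Now apply Theorem~\ref{thm galois}.
\end{proof}

\subsection{Counting}
Let $\mathcal F$ be a fundamental domain for $\Gamma_1(N)$ consisting of finitely many translates of the standard one, and put $\Sigma:=\nu(\mathcal F)\subset V$. A basis of $\Lambda$ gives real coordinates on $V$. After transforming one of the translates back to the standard domain, the components of $\nu$ become constants plus polynomials in $\tau$ whose coefficients are convergent series in $e(\tau/N)$ without constant term. Hence $\Sigma$ is bounded, and $\nu|_{\mathcal F}$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. The fibers of $\nu|_{\mathcal F}$ are discrete, so by o-minimality their cardinalities are bounded.

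\begin{lemma}\label{lem transcendental}
The set $\Sigma$ contains no infinite semialgebraic set.
\end{lemma}

\begin{proof}
Otherwise it contains a semialgebraic arc. Any two complex affine coordinates are algebraically dependent on this arc. Take $0\neq g\in S_f$ and $F_j(\tau):=\int_{i\infty}^\tau g(w)w^jdw$. By Lemma~\ref{lem normal} and since $m\geq1$, there is a non-zero complex polynomial $p$ with $p(F_0(\tau),F_1(\tau))=0$ for uncountably many $\tau$, hence for all $\tau\in\H$. For $n\in\Z$ we have $F_0(\tau+n)=F_0(\tau)$ and $F_1(\tau+n)=F_1(\tau)+nF_0(\tau)$. So $p(F_0(\tau),\,\cdot\,)$ vanishes identically whenever $F_0(\tau)\neq0$. As $F_0$ is not constant, this forces $p=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm finite}]
By the theorem of Pila and Wilkie \cite{PW}, a definable set without infinite semialgebraic subsets contains $O_\varepsilon(H^\varepsilon)$ rational points of height at most $H$. By Lemma~\ref{lem transcendental} this applies to $\Sigma$.

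Let $x\in Y(\overline\Q)$ be a torsion point of degree $n$. Since the construction of $\Delta_{f,x}$ is defined over $\Q$, all $n$ conjugates of $x$ are torsion points. By Proposition~\ref{prop order} they give $\gg n$ distinct rational points of $\Sigma$, each of height $O(n^c)$. Taking $\varepsilon=\frac1{2c}$ we see that $n$ is bounded. Then the orders in Proposition~\ref{prop order} are bounded as well. Thus the algebraic torsion points map to a finite subset of $\Sigma$, and there are only finitely many of them.

Finally, suppose that a point of $Y(\C)\setminus Y(\overline\Q)$ were a torsion point. The algebraic equivalence would spread out over a $\overline\Q$-variety dominating $Y$. By specialization, all but finitely many points of $Y(\overline\Q)$ would be torsion points, which we have just excluded.
\end{proof}

\end{document}
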